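\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}

\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\T}{\mathbb T}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\Exh}{\mathrm{Exh}}
\newcommand{\leB}{\le_{\mathrm B}}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\title[Minimal quotients by analytic $P$-ideals]{Minimal quotients by analytic $P$-ideals and by characterized subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

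\subjclass[2020]{Primary: 03E15, 54H11; Secondary: 22A05, 40A35, 46B45}
\keywords{Borel reducibility; analytic $P$-ideals; characterized subgroups; essential countability; turbulence; Schlumprecht space}

\begin{abstract}
Call a Borel equivalence relation minimal if it is not essentially countable, while every relation strictly below it under Borel reducibility is. The dichotomy theorems of Kechris--Louveau, Hjorth, and Hjorth--Kechris show that $E_1$, $E_2$, and $E_3$ are minimal. We construct continuum many pairwise incomparable minimal relations. They are $F_\sigma$ and turbulent, and each is bireducible with the coset relation of a subgroup of the circle of the form
$$
\{x\in\T:\I\text{-}\lim_n 2^nx=0\}.
$$

The proof rests on a dichotomy which holds for every analytic $P$-ideal $\I$: a relation reducible to equality modulo $\I$ is either essentially countable, or it lies above equality modulo a nontrivial ideal obtained from $\I$ by grouping coordinates into blocks. We also determine the analytic $P$-ideals $\I$ for which every $\I$-characterized subgroup of a compact metrizable abelian group is either locally compact in its Polish topology or $F_{\sigma\delta}$-complete.
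\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper is about the size, in the sense of Borel reducibility, of quotients by ideals and by the subgroups which ideals characterize. Ideals on $\omega$ are assumed to be proper and to contain the ideal $\Fin$ of finite sets. By a theorem of Solecki \cite{Sol}, the analytic $P$-ideals are exactly the ideals of the form
$$
\Exh(\varphi):=\{A\subseteq\omega:\lim_n\varphi(A\setminus n)=0\},
$$
where $\varphi$ is a lower semicontinuous submeasure (lscsm). The basic examples are the summable ideal $\I_{1/n}$, the ideal $\mathcal Z$ of sets of density zero, and the ideal $\emptyset\otimes\Fin$ of subsets of $\omega^2$ with finite vertical sections. An ideal is \emph{tall} if every infinite set has an infinite subset in the ideal.

Let $\T:=\mathbb R/\mathbb Z$, and let $\|x\|$ be the distance of $x\in\T$ from $0$. A subgroup of a compact metrizable abelian group $K$ is \emph{$\I$-characterized} if it equals
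$$
\mathsf H_{\bm a}(\I):=\{x\in K:\{n:\|a_nx\|\ge\varepsilon\}\in\I\text{ for all }\varepsilon>0\}
$$
for some sequence $\bm a=(a_n)$ of characters of $K$. For $K=\T$, the $a_n$ are integers.

Given equivalence relations $E,F$ on standard Borel spaces, we write $E\leB F$ if there is a Borel map $f$ such that $x\mathrel Ey$ if and only if $f(x)\mathrel Ff(y)$. The relation $E$ is \emph{essentially countable} if $E\leB F$ for some Borel $F$ with countable classes. An ideal $\I$ induces the relation $E_\I$ on $\mathcal P(\omega)$ given by $A\sd B\in\I$. As usual, $E_2:=E_{\I_{1/n}}$ and $E_3:=E_{\emptyset\otimes\Fin}$, while $E_1$ is eventual equality of real sequences.

\begin{definition}
A Borel equivalence relation $F$ is \emph{minimal} if it is not essentially countable and, for every $E\leB F$, either $E$ is essentially countable or $F\leB E$.
\end{definition}

\subsection{Literature}
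Three of the central dichotomy theorems of the subject imply that a specific relation is minimal. They are due to Kechris and Louveau \cite{KL} for $E_1$, to Hjorth \cite{Hj1} for $E_2$, and to Hjorth and Kechris \cite{HK} for $E_3$; see \cite{Kan} for an exposition. Up to bireducibility, we know of no other minimal relation in the literature. Of the three, only $E_2$ is turbulent in the sense of \cite{Hj2}.

Later work on turbulent relations went mostly in the negative direction. Farah \cite{Fa1} and Veli\v{c}kovi\'c \cite{Vel} used Tsirelson's space to construct new $F_\sigma$ $P$-ideals. Farah showed that turbulent relations have no finite basis \cite{Fa2}, and that some of them have no minimal turbulent relation below them \cite{Fa3}. The paper \cite{Fa3} also studies the relations below $c_0$-equalities, such as $E_{\mathcal Z}$, and shows that those which are reducible to an $F_\sigma$ relation as well are essentially countable. For Borel orbit relations of Polish groups with a two-sided invariant metric, Greb\'ik \cite{Gre}, building on Miller \cite{Mil}, proved the alternative ``essentially countable or above $E_3$'' under the hypothesis of classifiability by countable structures.

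A parallel alternative for subgroups was found by Leonetti \cite[Theorem 2.19]{Leo}: for a generalized density ideal $\I$, an uncountable proper $\I$-characterized subgroup of $\T$ must be $F_{\sigma\delta}$-complete. He showed that this fails for $\I_{1/n}$, and asked for which analytic $P$-ideals it holds \cite[Question 6.4]{Leo}. That question was the starting point of the present work.

\subsection{Objectives and Plan}
Our aim is to find out which dichotomies hold below an arbitrary analytic $P$-ideal. They turn out to be governed by its \emph{block ideals}, which are obtained by grouping coordinates into successive finite sets. This turns the search for minimal relations into a problem on block sequences, which we solve with methods from the geometry of Banach spaces. We prove the following.

\begin{enumerate}[label={\rm(\alph*)}]
\item There are continuum many pairwise incomparable minimal equivalence relations, all of them $F_\sigma$ and turbulent. They form an explicit family indexed by $s\in(0,1]$, in which $E_2$ corresponds to $s=1$ (Theorem \ref{thm:minimal}).
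\item For every analytic $P$-ideal $\I$, the nontrivial block ideals of $\I$ are the only obstructions to essential countability below $E_\I$ (Theorem \ref{thm:basis}).
\item The alternative ``essentially countable or above $E_3$'' holds below $E_\I$ exactly when $\I$ has no tall $F_\sigma$ block ideal. The same condition describes the ideals for which Leonetti's alternative, with ``locally compact'' in place of ``countable'', holds in all compact metrizable abelian groups (Theorem \ref{thm:boundary}). For the circle alone we prove only that the condition is sufficient.
\item The relations in (a) are bireducible with quotients of $\T$ by subgroups associated with the powers of $2$ (Theorem \ref{thm:powers}).
\end{enumerate}

Sections \ref{sec:main} and \ref{sec:examples} contain the statements, and Sections \ref{sec:proofsmain} and \ref{sec:proofsexamples} the corresponding proofs. Section \ref{sec:questions} lists what remains open.

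\section{Main results}\label{sec:main}

\subsection{Block ideals and essential countability}
For finite $F,G\subseteq\omega$, write $F<G$ if every element of $F$ is smaller than every element of $G$. A sequence $(F_m)$ of finite, possibly empty, sets is \emph{successive} if $F_m<F_n$ whenever $m<n$. We put $F_A:=\bigcup_{m\in A}F_m$.

\begin{definition}
An ideal $\J$ is a \emph{block ideal} of $\I$, written $\J\preceq\I$, if $\J=\{A\subseteq\omega:F_A\in\I\}$ for some successive sequence $(F_m)$. An ideal is \emph{trivial} if it has the form $\{A:A\cap S\in\Fin\}$ for some $S\subseteq\omega$.
\end{definition}

Apart from allowing empty blocks, $\preceq$ is the variant $\le_{\mathrm{RB}}^{++}$ of the Rudin--Blass order used in \cite{Kan}. It is transitive, and $\J\preceq\I$ implies $E_\J\leB E_\I$. If $\I=\Exh(\varphi)$, then $\J=\Exh(\psi)$ with $\psi(A):=\varphi(F_A)$.

\begin{theorem}\label{thm:basis}
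Let $\I$ be an analytic $P$-ideal and let $E\leB E_\I$. Then exactly one of the following holds\textup{:}
\begin{enumerate}[label={\rm(\roman*)}]
\item $E$ is essentially countable\textup{;}
\item $E_\J\leB E$ for some $\J\preceq\I$ which is either a tall $F_\sigma$ ideal or an isomorphic copy of $\emptyset\otimes\Fin$.
\end{enumerate}
\end{theorem}

In particular, every minimal relation below an analytic $P$-ideal is bireducible either with $E_3$ or with $E_\J$ for a tall $F_\sigma$ $P$-ideal $\J$. The proof also gives a combinatorial criterion for the existence of common lower bounds.

\begin{corollary}\label{cor:common}
Let $\I,\I'$ be analytic $P$-ideals. Some relation which is not essentially countable is Borel reducible to both $E_\I$ and $E_{\I'}$ if and only if $\I$ and $\I'$ have a common nontrivial block ideal.
\end{corollary}

\subsection{Continuum many minimal relations}
Fix $s\in(0,1]$ and, for $i\in\omega$, define $\theta_i$ and $p_i$ by
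$$
\theta_i:=s^{i+1}\qquad\text{and}\qquad 1/p_i:=1-2^{-i-1}.
$$
Thus $p_0=2$ and $p_i$ decreases to $1$. Let $c_{00}$ be the space of finitely supported real sequences, with its usual norms $|\cdot|_1$ and $|\cdot|_\infty$. For $P\subseteq\omega$, let $Px$ be the product of $x$ and the indicator $\mathbf 1_P$. Put $N^0(x):=|x|_\infty$ and
$$
N^{r+1}(x):=\max\Big\{N^r(x),\ \sup_{i}\,\max_{(P_l)}\,\theta_i\Big(\sum_l N^r(P_lx)^{p_i}\Big)^{1/p_i}\Big\},
$$
where $(P_l)$ ranges over the finite families of pairwise disjoint intervals. These norms increase to a norm $N_s\le|\cdot|_1$ on $c_{00}$. We extend it to all real sequences by $N_s(x):=\sup_nN_s([0,n)x)$. Finally, let $w_n:=(n+1)^{-1/2}$ and
$$
\cS_s:=\{A\subseteq\omega:N_s(Aw)<\infty\}.
$$

\begin{theorem}\label{thm:minimal}
For each $s\in(0,1]$, the family $\cS_s$ is a tall $F_\sigma$ $P$-ideal, so that $E_{\cS_s}$ is turbulent. In addition\textup{:}
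\begin{enumerate}[label={\rm(\roman*)}]
\item each $E_{\cS_s}$ is minimal\textup{;}
\item if $s\ne s'$, every relation which is Borel reducible to both $E_{\cS_s}$ and $E_{\cS_{s'}}$ is essentially countable, hence these two relations are incomparable\textup{;}
\item $E_{\cS_1}$ is bireducible with $E_2$.
\end{enumerate}
\end{theorem}

For $s<1$, the norm $N_s$ is a relative of Schlumprecht's norm \cite{Sch}; implicit norms involving several $\ell_p$-sums were used, for another purpose, in \cite{BFM}. The model for item (i) is the minimality of Schlumprecht's space \cite{AS}, and Lemma \ref{lem:upper} below is an estimate on rapidly increasing sequences in the style of those works. The additional difficulty here is that blocks of an ideal cannot be multiplied by scalars. Thus the vectors we need have to be produced at a prescribed size with coefficients $0$ and $1$ only. This is done in Lemma \ref{lem:scale}.

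\subsection{The scope of the \texorpdfstring{$E_3$}{E3} alternative}
If $\I$ is an analytic $P$-ideal, then every $\I$-characterized subgroup of a compact metrizable abelian group has a unique finer Polish group topology, by \cite[Theorem 2.11 and Proposition 4.1]{Leo}.

\begin{theorem}\label{thm:boundary}
For an analytic $P$-ideal $\I$, the following are equivalent\textup{:}
\begin{enumerate}[label={\rm(\roman*)}]
\item $\I$ has no tall $F_\sigma$ block ideal\textup{;}
\item every $E\leB E_\I$ is essentially countable or satisfies $E_3\leB E$\textup{;}
\item every $\I$-characterized subgroup of a compact metrizable abelian group is locally compact in its Polish topology or $F_{\sigma\delta}$-complete.
\end{enumerate}
They imply that every proper $\I$-characterized subgroup of $\T$ is countable or $F_{\sigma\delta}$-complete.
\end{theorem}

\section{Examples and Applications}\label{sec:examples}

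\subsection{Examples: Powers of two}
The subgroups $\mathsf H_{(2^n)}(\I)$ are described through binary digits in \cite[Theorem 3.1]{Leo}. Their quotients already realize all the relations of Theorem \ref{thm:minimal}.

\begin{theorem}\label{thm:powers}
For each $s\in(0,1]$, the coset relation of $\mathsf H_{(2^n)}(\cS_s)$ in $\T$ is bireducible with $E_{\cS_s}$. Hence these coset relations are minimal and pairwise incomparable.
\end{theorem}

\subsection{Applications: Density-like ideals}
An ideal is \emph{density-like} if it equals $\Exh(\varphi)$ for a lscsm $\varphi$ with the following property: for each $\varepsilon>0$ there is $\delta>0$ such that every sequence of pairwise disjoint finite sets of submeasure less than $\delta$ has an infinite subsequence whose union has submeasure less than $\varepsilon$. This class contains the generalized density ideals, among them $\mathcal Z$, and the inclusion is strict \cite{KwL}.

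\begin{corollary}\label{cor:densitylike}
Every density-like ideal satisfies the conditions of Theorem \ref{thm:boundary}. In particular, every $E\leB E_{\mathcal Z}$ is essentially countable or satisfies $E_3\leB E$.
\end{corollary}

\section{Proofs of Results from Section \ref{sec:main}}\label{sec:proofsmain}

We use the following known results.
\begin{enumerate}[label={\rm(F\arabic*)}]
\item\label{f:HKL} A Borel equivalence relation $R$ on a Polish space is Borel reducible to equality on $2^\omega$, unless there is a continuous reduction of $E_{\Fin}$ to $R$ \cite{HKL}.
\item\label{f:count} A Borel equivalence relation is essentially countable if there is a Borel map into a Polish space which sends each class to a countable set and distinct classes to disjoint sets \cite[Lemma 7.6.1]{Kan}.
\item\label{f:non} $E_3$ is not Borel reducible to any $F_\sigma$ relation, hence it is not essentially countable \cite{HjKL}. If $\J$ is a tall analytic $P$-ideal, then $E_\J$ is turbulent \cite{Ke3}, hence not essentially countable \cite{Hj2}.
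\item\label{f:lc} Orbit relations of Borel actions of locally compact Polish groups are essentially countable \cite{Ke1}.
\end{enumerate}
Throughout, $(i_m:m\in\omega)$ is a fixed sequence in which every element of $\omega$ occurs infinitely often.

\subsection{The dichotomy}
The first lemma is essentially contained in \cite{Ke3,Sol}. We include a proof since we need successive blocks.

\begin{lemma}\label{lem:ideals}
Let $\psi$ be a lscsm. Then $\J:=\Exh(\psi)$ is a nontrivial ideal if and only if $D_\varepsilon:=\{n:\psi(\{n\})<\varepsilon\}\notin\J$ for all $\varepsilon>0$. In this case, one of the following holds\textup{:}
\begin{enumerate}[label={\rm(\alph*)}]
\item a copy of $\emptyset\otimes\Fin$ is a block ideal of $\J$\textup{;}
\item there is $c>0$ such that $\psi(A)\le c$ implies $A\in\J$, and $\J$ has a tall $F_\sigma$ block ideal.
\end{enumerate}
\end{lemma}

\begin{proof}
If $D_\varepsilon\in\J$, then $\J=\{A:A\setminus D_\varepsilon\in\Fin\}$. Conversely, let $\J=\{A:A\cap S\in\Fin\}$. If every $S\cap D_\varepsilon$ were infinite, then $S$ would have an infinite subset on which $\sum\psi(\{n\})$ converges, and this subset would be in $\J$. Hence $D_\varepsilon\in\J$ for some $\varepsilon$.

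Let $\J$ be nontrivial, and suppose that there is no $c$ as in (b). Pick $A_i\notin\J$ with $\psi(A_i)\le2^{-i}$, and $\delta_i>0$ such that $\psi(A_i\setminus n)>\delta_i$ for all $n$. Choose successive finite sets $F_m\subseteq A_{i_m}$ with $\psi(F_m)>\delta_{i_m}$. If $B$ meets some $\{m:i_m=i\}$ in an infinite set, then $F_B\notin\J$. Otherwise $F_B\setminus\bigcup_{i\ge k}A_i$ is finite for each $k$, so that $F_B\in\J$. This gives (a).

If there is such a $c$, then $\J=\bigcup_n\{A:\psi(A\setminus n)\le c\}$ is $F_\sigma$. Choose successive finite sets $G_m\subseteq D_{2^{-m}}$ with $\psi(G_m)>c$. The restriction of $\J$ to $\bigcup_mG_m$ is proper, tall, and $F_\sigma$. Enumerating this union increasingly, we get the required block ideal.
\end{proof}

The next proposition is a more precise form of Theorem \ref{thm:basis}. The graphs in its proof are adapted from Miller \cite{Mil}. Its conclusion is an additive reduction, of the kind used in \cite{DH,Fa3,Hj1}.

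\begin{proposition}\label{prop:additive}
Let $\I=\Exh(\varphi)$, and let $f:X\to\mathcal P(\omega)$ be a Borel reduction to $E_\I$ of a relation $E$ which is not essentially countable. Then there are a Borel map $\Phi:\mathcal P(\omega)\to X$ and a successive sequence $(F_m)$ such that $\{A:F_A\in\I\}$ is a nontrivial ideal and
\begin{equation}\label{eq:additive}
\forall A\subseteq\omega,\qquad f(\Phi(A))\sd f(\Phi(\emptyset))\sd F_A\in\I.
\end{equation}
\end{proposition}

\begin{proof}
By \cite[Section 13]{Ke2}, we may assume that $X$ is a closed subset of $\omega^\omega$ and $f$ is continuous. The pseudometric $\rho(x,y):=\varphi(f(x)\sd f(y))$ is lower semicontinuous, and each $E$-class is $\rho$-closed and $\rho$-separable. Consider the Borel graphs
$$
G_{i,j}:=\{(x,y)\in E:2^{-j}<\rho(x,y)<2^{-i}\}.
$$
Relativizing to a real parameter, assume that $X$, $f$, and $\varphi$ are $\Delta^1_1$. Let $U_{i,j}$ be the union of the countably many $\Delta^1_1$ subsets of $X$ which are $G_{i,j}$-independent. We use two standard facts from the proof of the $G_0$-dichotomy \cite[Section 6]{KST}: the relation $x\in U_{i,j}$ is $\Pi^1_1$ in $(x,i,j)$, and every $G_{i,j}$-independent $\Sigma^1_1$ subset of $X$ is contained in $U_{i,j}$. In particular,
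$$
Y:=X\setminus\bigcup_i\bigcap_jU_{i,j}
$$
is $\Sigma^1_1$.

\begin{claim}
$Y\neq\emptyset$.
\end{claim}
\begin{proof}
Suppose not. Then $X$ has a countable partition into Borel sets $B$, each with an associated integer $i$, such that $B$ is $G_{i,i+2}$-independent and, for every $j$, the restriction of $G_{i,j}$ to $B$ has a Borel coloring $\chi_j:B\to\omega$. For $x,y\in B$, write $x\mathrel Ry$ if $x\mathrel Ey$ and $\rho(x,y)<2^{-i}$. This forces $\rho(x,y)\le2^{-i-2}$, so $R$ is a Borel equivalence relation on $B$. By separability, each $E$-class contains only countably many $R$-classes.

Give $B$ a finer Polish topology, with the same Borel sets, in which all the $\chi_j$ are continuous. We check that the $R$-classes are closed. Let $y_n\to y$, with all $y_n$ in one class. Given $j$, we have $\chi_j(y_n)=\chi_j(y_m)$, and hence $\rho(y_n,y_m)\le2^{-j}$, for all large $n,m$. Lower semicontinuity gives $\rho(y_n,y)\to0$. Since $E$-classes are $\rho$-closed, $y\mathrel Ry_n$ for all large $n$.

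The classes of $E_\Fin$ are not closed, so \ref{f:HKL} gives a Borel reduction of $R$ to equality. Combine these reductions, with disjoint ranges, over all the sets $B$. The resulting map is as in \ref{f:count}. Thus $E$ is essentially countable, a contradiction.
\end{proof}

We construct integers $0=M_0<M_1<\cdots$, a function $i\mapsto j(i)$, and nonempty $\Sigma^1_1$ sets $C_m$ of tuples $\bar x=(x_\sigma:\sigma\in2^m)$ of points of $Y$, so that the following hold for every $\bar x\in C_m$:
\begin{enumerate}[label={\rm(C\arabic*)}]
\item\label{c1} $x_\sigma\mathrel Ex_\tau$ and $\varphi((f(x_\sigma)\sd f(x_\tau))\setminus M_m)\le2^{-m}$ for all $\sigma,\tau\in2^m$;
\item\label{c2} $x_\sigma{\restriction}m$ and $c_\sigma:=f(x_\sigma)\cap M_m$ depend only on $\sigma$, and not on $\bar x$;
\item\label{c3} if $m>0$ and $b\in\{0,1\}$, then $(x_{\sigma b}:\sigma\in2^{m-1})\in C_{m-1}$;
\item\label{c4} $x_{0^m}\notin U_{i_n,j(i_n)}$ for all $n<m$.
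\end{enumerate}
We also require that the sets $F_m:=c_{0^m0}\sd c_{0^m1}$ satisfy
\begin{equation}\label{eq:sizes}
2^{-j(i_m)}<\varphi(F_m)<2^{-i_m}.
\end{equation}

Start with $C_0:=Y$. Given $C_m$, put $i:=i_m$. If $j(i)$ is not yet defined, pick any $\bar x\in C_m$ and choose $j(i)$ with $x_{0^m}\notin U_{i,j(i)}$. By this choice or by \ref{c4}, the $\Sigma^1_1$ set
$$
W:=\{x_{0^m}:\bar x\in C_m\}\setminus U_{i,j(i)}
$$
is nonempty. Hence it is not $G_{i,j(i)}$-independent. Take $\bar x^0,\bar x^1\in C_m$ whose coordinates at $0^m$ lie in $W$ and form an edge of $G_{i,j(i)}$, and put $y_{\sigma b}:=x^b_\sigma$. The points of $\bar y$ are pairwise $E$-equivalent. Hence, for a sufficiently large $M_{m+1}>M_m$, the tuple $\bar y$ satisfies \ref{c1} at level $m+1$, and the sets $c_\tau:=f(y_\tau)\cap M_{m+1}$ satisfy \eqref{eq:sizes}. Let $C_{m+1}$ consist of all tuples which satisfy \ref{c1}, \ref{c3}, and \ref{c4} at level $m+1$ and have the same data in \ref{c2} as $\bar y$. This set is $\Sigma^1_1$ and contains $\bar y$, which completes the construction.

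Identify $A\subseteq\omega$ with its indicator. By \ref{c2} and \ref{c3}, the points $x_{A\restriction m}$, taken from arbitrary tuples of $C_m$, converge to a point $\Phi(A)\in X$, and $\Phi$ is continuous. Moreover, $c_{\sigma b}\cap M_m=c_\sigma$ for $\sigma\in2^m$. Hence $F_m\subseteq I_m:=[M_m,M_{m+1})$ and, by the continuity of $f$,
$$
f(\Phi(A))\cap M_m=c_{A\restriction m}.
$$
If $A{\restriction}(m+1)=\sigma b$, it follows that the set in \eqref{eq:additive} meets $I_m$ in $(c_{\sigma b}\sd c_{0^mb})\cap I_m$. This has submeasure at most $2^{-m}$ by \ref{c3} and \ref{c1}. Summing over $m$ proves \eqref{eq:additive}.

Finally, \eqref{eq:sizes} shows that, for each $i$, the union of the blocks $F_m$ of submeasure less than $2^{-i}$ is not in $\I$. So $\{A:F_A\in\I\}$ is a nontrivial ideal by Lemma \ref{lem:ideals}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:basis}]
The alternatives exclude each other by \ref{f:non}. Suppose that (i) fails, and apply Proposition \ref{prop:additive}. By \eqref{eq:additive}, $\Phi(A)\mathrel E\Phi(B)$ if and only if $F_{A\sd B}\in\I$. Thus $E_\J\leB E$ for a nontrivial $\J\preceq\I$, and Lemma \ref{lem:ideals} gives (ii).
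\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:common}]
The \textsc{If} part follows from Lemma \ref{lem:ideals} and \ref{f:non}. Conversely, let $f,f'$ reduce a relation $E$, not essentially countable, to $E_\I$ and $E_{\I'}$. Place $\I$ on the even integers and $\I'$ on the odd ones. Their direct sum is an analytic $P$-ideal, and $(f,f')$ reduces $E$ to the associated relation. Apply Proposition \ref{prop:additive}, and let $(G_m)$ and $(G'_m)$ be the successive sequences coded by the even and the odd parts of the blocks. By \eqref{eq:additive}, both $G_A\in\I$ and $G'_A\in\I'$ are equivalent to $\Phi(A)\mathrel E\Phi(\emptyset)$. Hence the nontrivial ideal given by the proposition is a block ideal of both $\I$ and $\I'$.
\end{proof}

\subsection{The minimal relations}
Fix $s\in(0,1]$ and write $N:=N_s$. For $x\in c_{00}$, let
$$
V_i(x):=\max_{(P_l)}\Big(\sum_lN(P_lx)^{p_i}\Big)^{1/p_i},
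$$
where $(P_l)$ ranges again over the finite families of pairwise disjoint intervals. By construction,
\begin{equation}\label{eq:implicit}
N(x)=\max\{|x|_\infty,\ \sup_i\theta_iV_i(x)\}
\qquad\text{and}\qquad
N\le V_0\le V_1\le\cdots\le|\cdot|_1.
\end{equation}
The norms $N$ and $V_i$ are monotone in the absolute values of the coordinates. They do not change if the coordinates are moved by an increasing injection.

Vectors are called successive if their supports are, and we write $y_A:=\sum_{n\in A}y_n$. For finitely many successive vectors $y_n$ we have
\begin{equation}\label{eq:lower}
V_i\Big(\sum_ny_n\Big)^{p_i}\ge\sum_nV_i(y_n)^{p_i}
\qquad\text{and}\qquad
N\Big(\sum_ny_n\Big)\ge N\big((N(y_n))_n\big).
\end{equation}
The first inequality is immediate. The second follows from \eqref{eq:implicit} by induction on $r$, with $N^r$ in place of the outer norm on the right. By taking limits, the second inequality extends to infinite sums.

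In particular, $N(\sum_ny_n)\ge s(\sum_nN(y_n)^2)^{1/2}$. So, if $N(x)<\infty$, the norms of the tails of $x$ tend to $0$. Consequently, for successive vectors $u_m\in c_{00}$,
\begin{equation}\label{eq:Ju}
\J(u):=\{A:N(u_A)<\infty\}=\Exh(\psi),\qquad\text{where }\psi(A):=N(u_A).
\end{equation}
Thus $\cS_s$ is an $F_\sigma$ $P$-ideal. It is proper because $\sum_nw_n^2=\infty$, and it is tall because $w_n\to0$. Each of its block ideals has the form $\J(u)$, with $u_m=F_mw$.

Suppose that $\J(u)$ is a nontrivial ideal. Then
\begin{equation}\label{eq:sums}
\text{for each $\eta>0$ there is a successive sequence $(G_n)$ with $\eta\le N(u_{G_n})\le2\eta$.}
\end{equation}
Indeed, by Lemma \ref{lem:ideals} the sum of the $u_m$ with $N(u_m)<\eta$ has infinite norm, and so do its tails. We add these vectors one at a time until the norm reaches $\eta$, and then start a new block.

The next lemma is our only upper estimate on block sequences. It will be applied with two different choices of the functions $B_i$.

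\begin{lemma}\label{lem:upper}
Let $s<1$. Let $(y_n)$ be successive nonzero vectors in $c_{00}$, and let $k_0<k_1<\cdots$ be nonnegative integers such that
\begin{equation}\label{eq:rapid}
\theta_{k_n}\sum_{m<n}|y_m|_1\le N(y_n)\qquad\text{for all }n.
\end{equation}
Suppose that the functions $B_i:\Fin\to[0,\infty)$ satisfy\textup{:}
\begin{enumerate}[label={\rm(\alph*)}]
\item $V_i(y_n)\le B_i(\{n\})$ whenever $i\le k_n$\textup{;}
\item $\sum_lB_i(A_l)^{p_i}\le B_i(A)^{p_i}$ whenever the $A_l$ are successive nonempty subsets of $A$\textup{;}
\item $\theta_jB_j\le B_i$ whenever $i<j$.
\end{enumerate}
Then $V_i(y_A)\le8B_i(A)$ whenever $A$ is finite and $i\le k_n$ for all $n\in A$.
\end{lemma}

\begin{proof}
Put $K_i:=2\cdot4^{2^{-i}}$, so that $2\le K_i\le8$ and $K_i=4^{1-1/p_i}K_{i+1}$. We prove that $V_i(y_A)\le K_iB_i(A)$ by downward induction on $i$, for $A$ ranging over the subsets of a fixed finite set. For large $i$, only $A=\emptyset$ qualifies.

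Let $A\ne\emptyset$, $y:=y_A$, and $p:=p_i$. Take a partition of the support of $y$ into relative intervals $P$ which attains $V_i(y)$. No refinement does better, so $V_i(Py)=N(Py)$ for each $P$. Suppose that $P$ has at least two points. Then $|Py|_\infty<V_i(Py)$, and $\theta_jV_j(Py)\le sV_i(Py)<V_i(Py)$ for $j\le i$. Since $\theta_j\to0$, the supremum in \eqref{eq:implicit} is attained. Therefore
\begin{equation}\label{eq:higher}
N(Py)=\theta_jV_j(Py)\qquad\text{for some }j>i.
\end{equation}

Call $n\in A$ \emph{split} if the support of $y_n$ meets more than one piece of the partition. Let $A_P$ be the set of $n\in A$ such that $y_n$ is supported in $P$. Then $Py=y'+y_{A_P}+y''$, where each of $y',y''$ is zero or the restriction to $P$ of a vector with split index. With $j$ as in \eqref{eq:higher}, put
$$
A'_P:=\{n\in A_P:k_n<j\},\qquad A''_P:=A_P\setminus A'_P,\qquad n_P:=\max A'_P.
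$$
Here and below, terms which refer to an empty set are omitted. By \eqref{eq:implicit}, \eqref{eq:rapid}, and (a),
$$
\theta_jV_j(y_{A'_P})\le\theta_j\sum_{m<n_P}|y_m|_1+N(y_{n_P})\le2N(y_{n_P})\le2B_i(\{n_P\}).
$$
By the induction hypothesis and (c), we have $\theta_jV_j(y_{A''_P})\le K_{i+1}B_i(A''_P)$. Hence the triangle inequality for $V_j$ gives
\begin{equation}\label{eq:four}
N(Py)\le N(y')+2B_i(\{n_P\})+K_{i+1}B_i(A''_P)+N(y'').
\end{equation}
A bound of this form holds also when $P$ is a single point. In that case $Py$ is either part of a vector with split index, or a whole vector $y_n$, and then we put $n_P:=n$.

Raise \eqref{eq:four} to the power $p$, use $(t_1+\dots+t_4)^p\le4^{p-1}(t_1^p+\dots+t_4^p)$, and sum over $P$. The parts of a vector $y_n$ with split index contribute at most $V_i(y_n)^p\le B_i(\{n\})^p$ in total. The singletons of the split indices, the sets $\{n_P\}$, and the sets $A''_P$ can be listed as successive subsets of $A$. So (b) gives
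$$
V_i(y)^p\le4^{p-1}K_{i+1}^pB_i(A)^p=K_i^pB_i(A)^p,
$$
which completes the induction.
\end{proof}

\begin{lemma}\label{lem:scale}
Let $s<1$, and suppose that $\J(u)$ is a nontrivial ideal. For all $\varepsilon>0$ and $i\in\omega$ there are $j>i$ and an infinite successive sequence of finite sets $G$ such that
$$
\theta_jV_j(u_G)\ge\varepsilon\qquad\text{and}\qquad V_i(u_G)\le64\varepsilon.
$$
\end{lemma}

\begin{proof}
Choose $\eta\in(0,\varepsilon)$ so small that
\begin{equation}\label{eq:eta}
2\theta_i^{-1}t^{1/p_i}\le\theta_{i+1}t^{1/p_{i+1}}\qquad\text{for all }t\ge\varepsilon/\eta.
\end{equation}
Let $y_n:=u_{G_n}$ be as in \eqref{eq:sums}. Then $\eta\le V_j(y_n)\le2\eta/\theta_j$ for all $j$ and $n$. By a diagonal argument, we may assume that $v_j:=\lim_nV_j(y_n)$ exists for each $j$. We pass to a further subsequence, choosing at step $n$ first an integer $k_n$ and then the vector $y_n$. In this way we arrange that $i\le k_0<k_1<\cdots$, that $\theta_{k_n}\sum_{m<n}|y_m|_1\le\eta$, and that
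\begin{equation}\label{eq:profile}
v_j/2\le V_j(y_n)\le2v_j\qquad\text{for all }j\le k_n.
\end{equation}
In particular, \eqref{eq:rapid} holds. For $l,t\in\omega$ and finite $A$, define
$$
h_l(t):=\sup_{j>l}\theta_jv_jt^{1/p_j}\le2\eta t
\qquad\text{and}\qquad
B_l(A):=2\max\{v_l|A|^{1/p_l},\,h_l(|A|)\}.
$$
Condition (a) of Lemma \ref{lem:upper} follows from \eqref{eq:profile}. Condition (b) holds because $B_l(A)^{p_l}/|A|$ is a nondecreasing function of $|A|$. Condition (c) holds because $\theta_jB_j(A)\le2h_l(|A|)$ for $j>l$.

Let $t$ be the least integer with $h_i(t)>2\varepsilon$. Then $t>\varepsilon/\eta>1$, so that
$$
h_i(t)\le\frac t{t-1}\,h_i(t-1)\le4\varepsilon.
$$
In addition, \eqref{eq:eta} gives
$$
v_it^{1/p_i}\le2\eta\theta_i^{-1}t^{1/p_i}\le\theta_{i+1}v_{i+1}t^{1/p_{i+1}}\le h_i(t).
$$
By Lemma \ref{lem:upper}, $V_i(y_A)\le16h_i(t)\le64\varepsilon$ whenever $|A|=t$.

Now pick $j>i$ with $\theta_jv_jt^{1/p_j}>2\varepsilon$. If $|A|=t$ and $k_{\min A}\ge j$, then \eqref{eq:lower} and \eqref{eq:profile} give $\theta_jV_j(y_A)\ge\varepsilon$. It remains to take infinitely many successive such sets $A$.
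\end{proof}

\begin{proposition}\label{prop:embedding}
Let $s\in(0,1]$ and $C:=512/s$, and suppose that $\J(u)$ is a nontrivial ideal. Given reals $\varepsilon_n>0$ and integers $L_n\ge1$, there are finite sets $G_{n,l}$ \textup{(}$n\in\omega$, $l<L_n$\textup{)}, successive in the lexicographic order, such that
\begin{equation}\label{eq:embedding}
\frac12N\big((\varepsilon_n|T_n|)_n\big)\le N\Big(\sum_n\sum_{l\in T_n}u_{G_{n,l}}\Big)\le C\,N\big((\varepsilon_n|T_n|)_n\big)
\end{equation}
for every choice of sets $T_n\subseteq\{0,\ldots,L_n-1\}$.
\end{proposition}

\begin{proof}
If $s=1$, then $N=|\cdot|_1$. In this case it is enough to choose $G_{n,l}$ with $\varepsilon_n\le N(u_{G_{n,l}})\le2\varepsilon_n$, using \eqref{eq:sums}.

Let $s<1$. At step $n$, choose $k_n\in\omega$ larger than the previous ones and such that
$$
\theta_{k_n}\sum_{m<n}\sum_{l<L_m}|u_{G_{m,l}}|_1\le\varepsilon_n
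\qquad\text{and}\qquad L_n^{1-1/p_{k_n}}\le2.
$$
Apply Lemma \ref{lem:scale} with $\varepsilon_n$ and $i=k_n$. Let the $G_{n,l}$ be $L_n$ of the resulting sets, lying after all the earlier ones.

Fix $(T_n)$, and put $b_n:=\varepsilon_n|T_n|$ and $y_n:=\sum_{l\in T_n}u_{G_{n,l}}$. The sets chosen at step $n$ share the same $j>k_n$. Hence \eqref{eq:lower} and the triangle inequality give
$$
N(y_n)\ge\theta_jV_j(y_n)\ge\varepsilon_n|T_n|^{1/p_j}\ge b_n/2
\qquad\text{and}\qquad V_{k_n}(y_n)\le64b_n.
$$
The first inequality in \eqref{eq:embedding} now follows from \eqref{eq:lower}.

For the second one, discard the indices with $T_n=\emptyset$. The remaining vectors satisfy $N(y_n)\ge\varepsilon_n$, hence \eqref{eq:rapid}. The functions $B_i(A):=64V_i(Ab)$ satisfy condition (a) of Lemma \ref{lem:upper} by the last display, (b) by \eqref{eq:lower}, and (c) by \eqref{eq:implicit}. Therefore, for every finite $A$,
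$$
N(y_A)\le V_0(y_A)\le512V_0(Ab)\le CN(b).
$$
Taking the supremum over $A$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:minimal}]
We have seen that $\cS_s$ is a tall $F_\sigma$ $P$-ideal. By \ref{f:non}, $E_{\cS_s}$ is turbulent and not essentially countable.

\medskip
(i) Suppose that $E\leB E_{\cS_s}$ is not essentially countable. By Theorem \ref{thm:basis}, $E_\J\leB E$ for some nontrivial $\J=\J(u)\preceq\cS_s$. Apply Proposition \ref{prop:embedding} with $\varepsilon_n:=w_n$ and $L_n:=1$. Then $\bigcup_{n\in A}G_{n,0}\in\J$ if and only if $N(Aw)<\infty$. Hence $\cS_s\preceq\J$, and $E_{\cS_s}\leB E_\J\leB E$.

\medskip
(ii) The invariant which separates the relations is the growth of $g_s(k):=N_s(\mathbf 1_{[0,k)})$.

\begin{claim}\label{claim:growth}
There is $D_s<\infty$ such that $\frac12ks^n\le g_s(k)\le D_sks^n$ whenever $k=2^{2^n}$ and $n\ge1$.
\end{claim}
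\begin{proof}
Let $g(t):=\max\{1,\sup_i\theta_it^{1/p_i}\}$ for $t\ge1$. Clearly $g_s(k)\ge g(k)$. Since $g(t)^{p_i}/t$ is a supremum of monotone functions, on $[1,k]$ it is bounded by the larger of its values at the endpoints. Hence, for positive integers $t_l$ with $\sum_lt_l\le k$,
$$
\theta_i\Big(\sum_lg(t_l)^{p_i}\Big)^{1/p_i}\le\theta_i\max\{k^{1/p_i},g(k)\}\le g(k).
$$
Induction on $r$ gives $N^r(\mathbf 1_A)\le g(|A|)$ for all finite $A\ne\emptyset$. Thus $g_s(k)=g(k)$.

For $k=2^{2^n}$, the numbers $1$ and $\theta_ik^{1/p_i}$ have the form $ks^n\cdot s^{-q}2^{-2^q}$, with $q=n$ and $q=n-i-1$, respectively. The last factor is bounded over $q\in\mathbb Z$, and it equals $1/2$ for $q=0$.
\end{proof}

Let $s<s'$, write $N':=N_{s'}$, and suppose that (ii) fails. By Corollary \ref{cor:common}, there are successive vectors $(u_m)$ and $(u'_m)$ such that
$$
\{A:N(u_A)<\infty\}=\{A:N'(u'_A)<\infty\}
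$$
is a nontrivial ideal $\J$. After discarding finitely many indices, there is $\delta\in(0,1)$ such that, for all finite $A$,
\begin{equation}\label{eq:delta}
N(u_A)\le\delta\implies N'(u'_A)\le1
\qquad\text{and}\qquad
N'(u'_A)\le\delta\implies N(u_A)\le1.
\end{equation}
Otherwise there would be successive sets $A_r$ on which one of the two norms is at most $2^{-r}$ and the other exceeds $1$. By \eqref{eq:Ju}, their union would be both in $\J$ and outside $\J$.

Fix $k\ge1$. Put $\varepsilon:=\delta/(Cg_s(k))<1$, and pick an integer $L\in[3/\varepsilon,4/\varepsilon]$. Apply Proposition \ref{prop:embedding} to $N$ and $(u_m)$, with $\varepsilon_n:=\varepsilon$ and $L_n:=L$. For each $n$ we have $N(\sum_{l<L}u_{G_{n,l}})\ge\varepsilon L/2>1$. By \eqref{eq:delta} and the triangle inequality, there is $l(n)<L$ such that
$$
N'(u'_{G_{n,l(n)}})>\delta/L.
$$
Let $A:=\bigcup_{n<k}G_{n,l(n)}$. By \eqref{eq:embedding}, $N(u_A)\le C\varepsilon g_s(k)=\delta$. Hence \eqref{eq:delta} and \eqref{eq:lower} give
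$$
1\ge N'(u'_A)\ge\frac\delta L\,g_{s'}(k)\ge\frac{\delta^2}{4C}\cdot\frac{g_{s'}(k)}{g_s(k)}.
$$
Since $\delta$ and $C$ do not depend on $k$, the ratio $g_{s'}/g_s$ is bounded. This contradicts Claim \ref{claim:growth}.

\medskip
(iii) Apply Proposition \ref{prop:embedding} with $s=1$, $u_m:=\{m\}w$, $\varepsilon_n:=1/(n+1)$, and $L_n:=1$. We get $\I_{1/n}\preceq\cS_1$, so that $E_2\leB E_{\cS_1}$. The converse reduction follows from (i) and \ref{f:non}.
\end{proof}

\subsection{Characterized subgroups}

\begin{proof}[Proof of Theorem \ref{thm:boundary}]
(i) $\implies$ (ii). This follows from Theorem \ref{thm:basis}.

\medskip
(ii) $\implies$ (i) and (iii) $\implies$ (i). Suppose that $\J=\{A:F_A\in\I\}$ is a tall $F_\sigma$ block ideal. By \ref{f:non}, $E_\J$ is a counterexample to (ii). On $K:=(\mathbb Z/2\mathbb Z)^\omega$, define the characters $a_nx:=x(m)/2$ for $n\in F_m$, and $a_n:=0$ for the remaining $n$. Then $\mathsf H_{\bm a}(\I)=\J$. This subgroup is $F_\sigma$, and by \ref{f:non} and \ref{f:lc} its Polish topology is not locally compact. So (iii) fails.

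\medskip
(i) $\implies$ (iii). We use a gliding hump, as in \cite[Theorem 2.19]{Leo}. Write $\I=\Exh(\varphi)$, with $\varphi$ positive on singletons, and for $z\in\T^\omega$ put
$$
p_\varphi(z):=\inf\{\varepsilon>0:\varphi(\{n:\|z(n)\|\ge\varepsilon\})\le\varepsilon\}.
$$
The group $c_0(\I)$ of sequences which are $\I$-convergent to $0$ consists of those $z$ whose tails tend to $0$ with respect to $p_\varphi$, and it is $F_{\sigma\delta}$ in $\T^\omega$. Let $H:=\mathsf H_{\bm a}(\I)\subseteq K$, and let $d$ be a compatible invariant metric on $K$. By the proof of \cite[Theorem 2.11]{Leo} and by \cite[Remark 4.2]{Leo}, $p_\varphi$ is a complete group norm on $c_0(\I)$ whose topology refines the product topology, and $d(x,0)+p_\varphi(\bm ax)$ is a complete group norm inducing the Polish topology of $H$.

Suppose that $H$ is not locally compact. Then, for each $i$, the open ball of radius $2^{-i-1}$ contains an infinite $3\delta_i$-separated set, for some $\delta_i>0$. Take a sequence of distinct points of this set which converges in $K$. Its consecutive differences provide points $x\in H$, arbitrarily close to $0$ in $K$, with $2\delta_i<p_\varphi(\bm ax)<2^{-i}$. Hence we can recursively choose $x_m\in H$ and successive intervals $I_m$ so that the restriction $z_m$ of $\bm ax_m$ to $I_m$ satisfies
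$$
d(x_m,0)<2^{-m},\qquad p_\varphi(\bm ax_m-z_m)<2^{-m},\qquad\delta_{i_m}<p_\varphi(z_m)<2^{-i_m}.
$$
The map $A\mapsto x_A:=\sum_{m\in A}x_m$ is continuous into $K$, and $\bm ax_A-z_A\in c_0(\I)$ by completeness. Therefore the preimage of $H$ under this map is $\J:=\Exh(\psi)$, where $\psi$ is the lscsm $A\mapsto p_\varphi(z_A)$. By Lemma \ref{lem:ideals}, $\J$ is a nontrivial ideal.

Suppose that case (b) of that lemma holds, with constant $c$, and put $F_m:=\{n:\|z_m(n)\|\ge c\}$. If $A\in\J$, then $F_A\in\I$. Conversely, if $F_A\in\I$, then $\psi(A\setminus n)\le c$ for large $n$, so that $A\in\J$. Thus $\J\preceq\I$, and $\I$ has a tall $F_\sigma$ block ideal, against (i).

So case (a) holds, and the $F_{\sigma\delta}$-complete set $\emptyset\otimes\Fin$ is a continuous preimage of $H$. As $H$ is $F_{\sigma\delta}$, it is $F_{\sigma\delta}$-complete.

\medskip
The final assertion follows from (iii), since a proper subgroup of $\T$ with a finer locally compact Polish group topology is countable. This is shown in the last step of the proof of \cite[Theorem 2.19]{Leo}.
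\end{proof}

\section{Proofs of Results from Section \ref{sec:examples}}\label{sec:proofsexamples}

\begin{proof}[Proof of Theorem \ref{thm:powers}]
Write $H:=\mathsf H_{(2^n)}(\cS_s)$ and $\nu(x):=N_s((w_n\|2^nx\|)_n)$. Since $w_n\le\sqrt{r+1}\,w_{n+r}$, for all $x\in\T$ and $D\subseteq\omega$ we have
\begin{equation}\label{eq:shift}
\Big(\forall n,\ \|2^nx\|\le\sum_{r\ge0}2^{-r}\mathbf 1_D(n+r)\Big)
\implies\nu(x)\le N_s(Dw)\sum_{r\ge0}2^{-r}\sqrt{r+1}.
\end{equation}
The hypothesis of \eqref{eq:shift} holds for $D:=\{n:\|2^nx\|\ge1/4\}$, because $\|2^{n+1}x\|=2\|2^nx\|$ for $n\notin D$. Hence $\nu$ is finite on $H$. Conversely, $\nu(x)<\infty$ implies $x\in H$ by the monotonicity of $N_s$. Thus $H=\{x:\nu(x)<\infty\}$.

For $A\subseteq\omega$, put $x_A:=\sum_{m\in A}2^{-3m-1}$. Given $A,B\subseteq\omega$, let $x:=x_A-x_B$ and $D:=\{3m:m\in A\sd B\}$. Then the hypothesis of \eqref{eq:shift} holds, and $\|2^nx\|\ge1/2-1/14$ for $n\in D$. So $x\in H$ if and only if $D\in\cS_s$. Since $w_m/\sqrt3\le w_{3m}\le w_m$, this is equivalent to $A\sd B\in\cS_s$. Therefore $A\mapsto x_A$ reduces $E_{\cS_s}$ to the coset relation of $H$.

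For the other direction, apply Proposition \ref{prop:embedding} with $u_m:=\{m\}w$, $L_n:=2^n$, and $\varepsilon_n:=w_n/L_n$. For $x\in\T$, define
$$
T_n(x):=\{l<L_n:l/L_n\in2^nx+[0,1/2)\text{ in }\T\}
\quad\text{and}\quad
f(x):=\bigcup_n\bigcup_{l\in T_n(x)}G_{n,l}.
$$
The symmetric difference of two half-circles at distance $t\le1/2$ consists of two arcs of length $t$. Hence $\varepsilon_n|T_n(x)\sd T_n(y)|$ differs from $2w_n\|2^n(x-y)\|$ by at most $2\varepsilon_n$. Since $\sum_n\varepsilon_n<\infty$, it follows from \eqref{eq:embedding} that $f(x)\sd f(y)\in\cS_s$ if and only if $\nu(x-y)<\infty$. Thus $f$ is the required Borel reduction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:densitylike}]
Let $\varphi$ witness that $\I$ is density-like. Suppose that $\J=\Exh(\psi)$, with $\psi(A)=\varphi(F_A)$, is a tall $F_\sigma$ block ideal. Block ideals of $\J$ are $F_\sigma$, so case (b) of Lemma \ref{lem:ideals} holds, with some constant $c$. Let $\delta$ correspond to $\varepsilon:=c$; we may assume that $\delta\le c$.

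By tallness, $\psi(\{n\})\to0$, while $\psi(\omega\setminus n)>c$ for all $n$. So there is a successive sequence $(A_r)$ with $\delta/2<\psi(A_r)<\delta$. The union $A$ of a suitable infinite subsequence satisfies $\psi(A)<c$, hence $A\in\J$. But every tail of $A$ has submeasure greater than $\delta/2$, a contradiction.
\end{proof}

\section{Open Questions}\label{sec:questions}

The counterexamples in the proof of Theorem \ref{thm:boundary} live in the Cantor group. For the circle, the following part of \cite[Question 6.4]{Leo} remains.

\begin{question}
Does every tall $F_\sigma$ $P$-ideal characterize an uncountable proper subgroup of $\T$ which is not $F_{\sigma\delta}$-complete?
\end{question}

By Theorem \ref{thm:basis}, the minimal turbulent relations below analytic $P$-ideals come from tall $F_\sigma$ ideals. All our examples come from norms.

\begin{question}
Let $\J$ be a tall $F_\sigma$ $P$-ideal such that $E_\J$ is minimal. Does $\J$ have a nontrivial block ideal of the form $\{A:\sum_{n\in A}x_n\text{ converges}\}$, where $(x_n)$ is an unconditional basic sequence in a Banach space?
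\end{question}

Finally, all the minimal relations mentioned in this paper are bireducible with relations induced by ideals.

\begin{question}
Is every minimal Borel equivalence relation bireducible with $E_\J$ for some Borel ideal $\J$?
\end{question}

\end{document}
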